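\documentclass{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\rpm}{\texttt{RPM}}
\newcommand{\rs}{\texttt{rs}}
\newcommand{\bt}{\beta_T}
\newcommand{\last}{\operatorname{last}}
\newcommand{\lo}{\operatorname{lo}}
\newcommand{\hi}{\operatorname{hi}}
\newcommand{\E}{\mathbb{E}}

\title{Reachability-Preserving Minors: A Tight Reduction to Bridge Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2017, Goranci, Henzinger, and Peng proved that every directed graph with $k$ terminals has a minor on $O(k^3)$ nodes with the same reachability among the terminals, and that $\Omega(k^2)$ nodes are sometimes needed.
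We settle the exponent and improve both bounds, using the bridge girth method of Bodwin, Hoppenworth, and Trabelsi.
Let $\rpm(k)$ be the worst-case size of the smallest such minor.
Our results come in two parts:
\begin{itemize}
\item Up to a constant factor, $\rpm(k)$ equals the extremal function of bridge-free path systems with $k$ sources and $k$ sinks. This remains true if only bridges on at most four paths are forbidden.
\item We bound this extremal function, and obtain
$$k^3/2^{O(\sqrt{\log k})} \le \rpm(k) \le k^3/2^{\Omega(\log^* k)}.$$
\end{itemize}
So the exponent is $3$, and yet $o(k^3)$ nodes always suffice.
A stronger upper bound would imply a stronger bound for the Ruzsa-Szemer\'edi problem.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In vertex sparsification, a large graph with a few distinguished \emph{terminals} is replaced by a small graph in which the terminals relate to each other in the same way.
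One often asks that the small graph be a \emph{minor} of the large one, so that it inherits structure such as planarity or low treewidth.
Well-studied cases include distance-preserving minors \cite{KNZ14}, distance-approximating minors \cite{CGH16}, Steiner point removal \cite{Filtser18}, and reachability-preserving minors \cite{GHP20}.
This paper is about the last of these.

When the small graph is a subgraph, its worst-case size can often be identified with the answer to a \emph{girth problem}.
Alth\"ofer et al.~\cite{ADDJS93} did this for spanners.
Bodwin, Hoppenworth, and Trabelsi \cite{BHT23} introduced the bridge girth of path systems, and did it for reachability preservers and several related objects.
Minors seem less suited to this approach, since contractions create routes that the input graph never had.
We show that the approach works for them nonetheless:
\begin{enumerate}
\item We reduce, in both directions, between reachability-preserving minors and a bridge girth problem.
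\item We determine the extremal function of that problem up to a factor of $k^{o(1)}$.
\end{enumerate}

\subsection{Minors and Bridge Girth}

\subsubsection{Previous Bounds for Minors}

\begin{definition}[Reachability-Preserving Minors \cite{GHP20}]
Let $G$ be a directed graph with $k$ terminals.
A minor of $G$ is obtained by deleting edges, deleting nonterminal nodes, and contracting edges, without ever merging two terminals.
A minor $H$ is reachability-preserving if, for all terminals $s,t$, there is an $s \leadsto t$ path in $H$ iff there is one in $G$.

We write $\rpm(k)$ for the least integer such that every directed graph with $k$ terminals has a reachability-preserving minor on $\le \rpm(k)$ nodes.
\end{definition}

\begin{theorem}[\cite{GHP20}] \label{thm:ghp}
$\Omega(k^2) \le \rpm(k) \le O(k^3)$.
\end{theorem}

The upper bound counts branching events in a minimal subgraph, following Coppersmith and Elkin \cite{CE06} and Abboud and Bodwin \cite{AB24}.
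The lower bound is a directed grid, in the spirit of the grid used by Krauthgamer, Nguyen, and Zondiner for distances \cite{KNZ14}.
Karczmarz and W{\l}odarczyk \cite{KW26} recently extended the quadratic lower bound to planar sparsifiers that need not be minors.
Planar inputs cannot give much more, as they have reachability-preserving minors on $O(k^2 \log k)$ nodes \cite{GHP20}.
Neither can counting the possible reachability relations, since each takes only $k^2$ bits to describe.
To our knowledge, neither side of Theorem \ref{thm:ghp} has been improved.

\subsubsection{Terminal Path Systems}

\begin{definition}[Path Systems and Bridge Girth \cite{BHT23}]
A path system $S=(V,\Pi)$ consists of a node set $V$ and a multiset $\Pi$ of paths, each a sequence of distinct nodes.
Its size is $\|S\| := \sum_{\pi \in \Pi} |\pi|$, where $|\pi|$ counts nodes.

For $b \ge 2$, a $b$-bridge consists of distinct nodes $v_1,\dots,v_b$ and distinct paths $\pi_1,\dots,\pi_b$, where $v_i$ precedes $v_{i+1}$ on the \emph{arc} $\pi_i$ for each $i<b$, and $v_1$ precedes $v_b$ on the \emph{river} $\pi_b$.
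These nodes need not be consecutive on their paths.
The bridge girth of $S$ is the least $b$ for which it has a $b$-bridge.
\end{definition}

The extremal functions in \cite{BHT23} fix the number of nodes.
For minors, that number is the quantity to be bounded, so we fix the number of \emph{endpoints} instead.

\begin{definition}[Terminal Path Systems]
A $k$-terminal path system is an acyclic path system whose nodes are partitioned into $\le k$ sources, $\le k$ sinks, and any number of internal nodes, such that:
\begin{itemize}
\item each path consists of a source, then zero or more internal nodes, then a sink, and
\item each internal node lies on at least two paths.
\end{itemize}
We write $\bt(k,g)$ for the maximum size of a $k$-terminal path system of bridge girth $>g$.
The case $g=\infty$ forbids all bridges.
\end{definition}

Our proofs pass through one more extremal function, which records only the endpoints of the paths.

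\begin{definition}[Triangular Matchings]
Let $D \subseteq X \times Y$ be a bipartite graph.
An ordered matching $(u_1,v_1),\dots,(u_r,v_r)$ in $D$ is triangular if $(u_i,v_\ell) \notin D$ whenever $i<\ell$.
We write $\mu(k)$ for the maximum of $\sum_j |M_j|^2$, over all such graphs with $|X|=|Y|=k$ and all partitions of their edges into triangular matchings $M_j$.
\end{definition}

Matchings that admit such an order are also called \emph{uniquely restricted} \cite{GHL01}.
An induced matching is triangular in every order.

\subsection{Reductions Between Minors and Bridge Girth}

Our main theorem is that all of these functions agree.

\begin{theorem} \label{thm:main}
$\rpm(k) = \Theta(\bt(k,\infty)) = \Theta(\bt(k,4)) = \Theta(\mu(k))$.
\end{theorem}

The upper bound also holds for the number of edges in the minor.
It is attained by a polynomial-time algorithm, essentially the natural one from \cite{GHP20}: contract within strongly connected components, delete edges for as long as possible, and then contract the nonterminals of in-degree $1$.
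Thus this algorithm has optimal worst-case output size, up to a constant factor.

\subsubsection{Technical Overview: From Minors to Path Systems}

The central tool of \cite{BHT23} is an \emph{independence lemma}, which converts a minimal reachability preserver into a bridge-free path system of about the same size.
That lemma moves the endpoints of the demand pairs, so it could turn $k$ terminals into $k^2$.
We prove a version that keeps the endpoints.
Each edge is assigned to a pair that requires it, as in \cite{AB24}.
Each pair then lists the heads of its edges, as in the analysis of online preservers in \cite{BHT23}.
The new step is to choose the assignment so that the lists end as early as possible, which eliminates the bridges that end at a sink.

In the resulting system, the paths that cross any one path give a triangular matching on their endpoints.
This uses only bridges on at most four paths.

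\subsubsection{Technical Overview: From Matchings to Minors}

For each triangular matching we build a copy of the grid from \cite{GHP20}, and we glue the grids together along their terminals.
Gluing hard instances along a combinatorial design is an idea of Cheung, Goranci, and Henzinger \cite{CGH16}, who used Steiner systems.
Our grids overlap far more, and a terminal pair that is unreachable in one grid will typically be reachable through another.
So we give each matching edge \emph{two} adjacent rows, and rely only on the fact that the lower source cannot reach the upper sink.
Planarity turns these few constraints into disjointness of many paths.

If the matchings are induced, then each relevant terminal pair is attached to only one grid, and this already proves $\rpm(k) \ge k^{3-o(1)}$.
For triangular matchings, a minor can try to route a pair backwards through a different grid, by contracting a path.
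After a random cleaning step, we show that a grid used in this way loses more of its own pairs than it gains.
The grids have no spare capacity in total, so this never happens.

\subsection{New Extremal Bounds}

Let $k^2/\rs(k)$ be the maximum number of edges in a $k$-node graph whose edges can be partitioned into $\le k$ induced matchings.
Determining $\rs$ is the Ruzsa-Szemer\'edi problem \cite{RS78}.
Combining Theorem \ref{thm:main} with our bounds on $\mu$ gives the following (see Table \ref{tbl:bounds}).

\begin{corollary} \label{cor:bounds}
For all sufficiently large $k$,
$$\frac{k^3}{2^{O(\sqrt{\log k})}} \le \rpm(k) \le \frac{k^3}{2^{\Omega(\log^* k)}}.$$
Moreover, $\rpm(k) = \Omega(k^3/\rs(k)^2)$.
\end{corollary}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llll}
\hline
\textbf{Bound on $\rpm(k)$} & \textbf{Previous} & \textbf{New} & \textbf{Implied By}\\
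\hline
Lower & $\Omega(k^2)$ \cite{GHP20} & $k^3/2^{O(\sqrt{\log k})}$ & Thms \ref{thm:main}, \ref{thm:mulower}\\
Upper & $O(k^3)$ \cite{GHP20} & $k^3/2^{\Omega(\log^* k)}$ & Thms \ref{thm:main}, \ref{thm:muupper}\\
\hline
\end{tabular}
\caption{Reachability-preserving minors of general directed graphs. \label{tbl:bounds}}
\end{table}

The lower bound holds for DAGs that become planar when their terminals are removed.
It also applies to minors that approximate directed terminal distances within any finite factor, since these preserve reachability.
For comparison, undirected graphs have minors of distortion $O(\log k)$ with no nonterminals at all \cite{Filtser18}.

The upper bound depends on $4$-bridges.
The branching argument behind Theorem \ref{thm:ghp} corresponds to forbidding $2$- and $3$-bridges, and we show in Appendix \ref{app:three} that $\bt(k,3)=\Theta(k^3)$.

\subsection{Open Problems}

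We do not determine the subpolynomial factor in Corollary \ref{cor:bounds}.
An upper bound of $k^3/2^{\omega(\log^* k)}$ would give $\rs(k) = 2^{\omega(\log^* k)}$, improving on the bound of Fox \cite{Fox11}.
The lower bound may be more approachable, since triangular matchings are less constrained than induced ones.
Can they be packed much more densely, or is $\mu(k) = k^3/\rs(k)^{\Theta(1)}$?

\section{Preliminaries}

We use the following conventions.
\begin{itemize}
\item A path system is \emph{acyclic} if one total order on its nodes agrees with the order of every path. The \emph{degree} of a node is the number of paths containing it. In an acyclic system with no $2$-bridges, two paths share at most one node.

\item A sub-matching of an ordered matching inherits its order. If the matching is triangular in $D$, then the sub-matching is triangular in every subgraph of $D$ that contains it.

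\item Each node $x$ of a minor $H$ of $G$ has a \emph{branch set} $B(x)$, consisting of the nodes of $G$ that were merged into $x$. Branch sets are pairwise disjoint, and each is connected when directions are ignored. The branch set of a terminal contains that terminal and no other, and the remaining branch sets contain no terminals. For each edge $(x,y)$ of $H$, we fix an edge of $G$ from $B(x)$ to $B(y)$ that \emph{represents} it.

\item For a totally ordered set $W$, a set $Z \subseteq W \times W$ is \emph{closed} if
$$(i,\ell),(i',\ell') \in Z, \quad i<i', \quad \ell>\ell' \qquad \Longrightarrow \qquad (i,\ell'),(i',\ell) \in Z.$$
This is the Monge property familiar from planar reachability (see e.g.\ \cite{IKLS17}).
\end{itemize}

The next lemma is used only in Section \ref{sec:lower}.
It says that we may thin out the matchings so that a closed set cannot collect many off-diagonal edges without also collecting a discarded edge.

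\begin{lemma}[Cleaning Lemma] \label{lem:cleaning}
Let $D$ be partitioned into triangular matchings $M_j$.
There are sub-matchings $M'_j \subseteq M_j$, with union $D'$, that have the following properties:
\begin{itemize}
\item (Size) $\sum_j |M'_j|^2 = \Omega\big(\sum_j |M_j|^2\big)$.
\item (Sparse Windows) Fix any $j$, and write $M'_j$ as $(u_1,v_1),\dots,(u_r,v_r)$. Let $W \subseteq [r]$ be a nonempty interval, let $Z \subseteq W \times W$ be closed, and let
$$F(Z) := D \cap \{(u_i,v_\ell) \mid (i,\ell) \in Z,\ i \ne \ell\}.$$
If $F(Z) \subseteq D'$, then $|F(Z)| < |W|/4$.
\end{itemize}
\end{lemma}

The proof is in Appendix \ref{app:cleaning}.
For induced matchings there is nothing to prove, since $F(Z)$ is always empty.

\section{Bounds on the Function $\mu$}

Any partition has $\sum_j |M_j| \le k^2$ and $|M_j| \le k$, so $\mu(k) \le k^3$.
A single perfect matching shows that $\mu(k) \ge k^2$.

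\subsection{Lower Bounds}

\begin{theorem} \label{thm:mulower}
$\mu(k) \ge k^3/2^{O(\sqrt{\log k})}$ and $\mu(k) \ge k^3/(4\,\rs(k)^2)$.
\end{theorem}
\begin{proof}
The first bound is the construction of Ruzsa and Szemer\'edi \cite{RS78}.
Let $N = \lfloor k/3 \rfloor$.
By Behrend's theorem \cite{Behrend46}, there is a set $A \subseteq [N]$ of size $N/2^{O(\sqrt{\log N})}$ with no nontrivial $3$-term arithmetic progression.
Take $X,Y$ to be copies of $[k]$, and for $z \in [N]$ let
$$M_z := \{(z+a,\ z+2a) \mid a \in A\}.$$
An edge determines both $a$ and $z$, so these matchings are disjoint.
If $(z+a, z+2a')$ is an edge of their union, with $a,a' \in A$, then $2a'-a \in A$, and so $a=a'$.
Hence the matchings are induced, and $\mu(k) \ge N|A|^2$.

For the second bound, take a graph realizing $\rs(k)$ and pass to a bipartite subgraph with at least half of its edges.
This subgraph is partitioned into $\le k$ induced matchings, and the Cauchy-Schwarz inequality gives the claim.
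\end{proof}

\subsection{Upper Bounds}

In this section we prove:
\begin{theorem} \label{thm:muupper}
$\mu(k) \le k^3/2^{\Omega(\log^* k)}$ for all sufficiently large $k$.
\end{theorem}

For induced matchings, this would follow from Fox's bound for the triangle removal lemma \cite{Fox11}.
The usual reduction does not apply here, because the nodes of a triangular matching can span quadratically many edges.
Instead we adapt his entropy increment method (see also \cite{MS19}).

\subsubsection{Setup}

Write $\mu(k) = 2\delta k^3$, so that $\delta \le 1/2$, and take an extremal partition.
Delete all matchings with fewer than $\delta k$ edges.
This lowers $\sum_j |M_j|^2$ by at most $\delta k^3$, and so the remaining graph $D \subseteq X \times Y$ satisfies
$$|D| \ge \delta k^2 \qquad \text{and} \qquad |M_j| \ge \delta k \text{ for all } j.$$
Let $X_j \subseteq X$ and $Y_j \subseteq Y$ be the nodes covered by $M_j$.

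Consider a partition of $X$ and a partition of $Y$.
If $u \in X$ lies in part $U$ and $v \in Y$ lies in part $V$, we call $U \times V$ the \emph{cell} of $(u,v)$, and we define densities
$$f(u,v) := \frac{|D \cap (U \times V)|}{|U||V|}, \qquad a_j(u) := \frac{|X_j \cap U|}{|U|}, \qquad b_j(v) := \frac{|Y_j \cap V|}{|V|}.$$
Let $(u,v)$ be a uniformly random edge of $D$, and let $M_j$ be its matching.
The \emph{potential} of the two partitions is
$$\Phi := \E\left[\ln f(u,v) + \ln a_j(u) + \ln b_j(v)\right].$$
We always have $\Phi \le 0$, and the one-part partitions have $\Phi \ge 3 \ln \delta$.
Primed symbols will refer to refined partitions.

\begin{lemma}[Weak Regularity \cite{FK99}] \label{lem:fk}
Let $\gamma>0$.
Any partitions of $X,Y$ with $\le m$ parts each have refinements with $\le m 2^{1/\gamma^2}$ parts each such that, for all $A \subseteq X$ and $B \subseteq Y$,
$$\Big|\, |D \cap (A \times B)| - \sum_{(x,y) \in A \times B} f'(x,y) \Big| \le \gamma k^2.$$
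\end{lemma}
\begin{proof}
While some $A,B$ violate the inequality, split every part along $A$ or $B$.
By Cauchy-Schwarz, the change in the density function has mean square $>\gamma^2$.
By orthogonality, the mean square of the density function grows by that amount.
It never exceeds $1$, so there are at most $1/\gamma^2$ rounds.
\end{proof}

\subsubsection{Increasing the Potential}

\begin{lemma} \label{lem:increment}
Suppose that the partitions have $\le m$ parts each.
Let $\eta := 1/200$ and $\gamma := \delta^3/(3 \cdot 80^3 m^2)$.
If $\gamma k^2 \ge 1$, then the refinements from Lemma \ref{lem:fk} satisfy $\Phi' \ge \Phi + \eta^2/5$.
\end{lemma}
\begin{proof}
Suppose not.
For the random edge $(u,v)$, with cell $U \times V$ and matching $M_j$, we compare three pairs of distributions:
\begin{enumerate}
\item the refined cell of a uniform element of $D \cap (U \times V)$, and that of a uniform element of $U \times V$;
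\item the refined part of a uniform element of $X_j \cap U$, and that of a uniform element of $U$;
\item the refined part of a uniform element of $Y_j \cap V$, and that of a uniform element of $V$.
\end{enumerate}
Their likelihood ratios are $f'/f$, $a'_j/a_j$, and $b'_j/b_j$, respectively.
Given its cell, the random edge is uniform in $D \cap (U \times V)$.
Given $j$ and $U$, the node $u$ is uniform in $X_j \cap U$, and similarly for $v$.
So $\Phi'-\Phi$ is the expected sum of the three Kullback-Leibler divergences.
By Pinsker's inequality, each divergence is at least twice the square of the total variation distance.
Hence, except with probability $1/10$, all three distances are at most $\eta$.

Let $A$ be the set of nodes in $X_j \cap U$ whose edges come no later than $(u,v)$ in $M_j$.
Let $B$ be the set of nodes in $Y_j \cap V$ whose edges come no earlier than $(u,v)$.
Since $M_j$ is triangular,
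\begin{equation} \label{eq:oneedge}
|D \cap (A \times B)| = 1.
\end{equation}
We also have the following estimates.
\begin{itemize}
\item $f(u,v) \ge \delta/20$, except with probability $1/20$. Indeed, the sparser cells hold at most $\delta k^2/20$ edges in total.
\item $|X_j \cap U| \ge \delta k/(20m)$, except with probability $1/20$. Indeed, the parts that violate this hold at most $\delta k/20$ nodes of $X_j$ in total. The same holds for $Y_j \cap V$.
\item $|A| \ge |X_j \cap U|/4$, except with probability $1/4$. Indeed, given $j$ and $U$, the value $|A|$ is uniform in $\{1,\dots,|X_j \cap U|\}$. The same holds for $B$ and $Y_j \cap V$.
\end{itemize}
The failure probabilities sum to $1/10 + 3/20 + 1/2 < 1$, so we may fix an edge $(u,v)$ with all of these properties.

Call a pair $(x,y) \in U \times V$ \emph{thin} if $f'(x,y) < f(u,v)/2$.
This depends only on its refined cell.
If a fraction $\theta$ of $U \times V$ is thin, then at most a fraction $\theta/2$ of $D \cap (U \times V)$ is thin.
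The first comparison therefore gives $\theta \le 2\eta$.
By the other two comparisons, at most a fraction $4\eta$ of $(X_j \cap U) \times (Y_j \cap V)$ is thin.
The set $A \times B$ occupies at least $1/16$ of this product, so at most a fraction $64\eta < 1/2$ of it is thin.
Thus
$$\sum_{(x,y) \in A \times B} f'(x,y) \ \ge\ \frac{|A||B| f(u,v)}{4} \ \ge\ \left(\frac{\delta k}{80m}\right)^2 \frac{\delta}{80} \ =\ 3\gamma k^2.$$
But by Lemma \ref{lem:fk} and \eqref{eq:oneedge}, this sum is at most $1+\gamma k^2 \le 2\gamma k^2$, a contradiction.
\end{proof}

\subsubsection{Proof Wrapup}

Start from the one-part partitions, and apply Lemma \ref{lem:increment} for as long as its hypothesis holds.
Let $x_i$ be the value of $1/\gamma$ after $i$ rounds.
Then
$$x_0 = 3 \cdot 80^3/\delta^3 \qquad \text{and} \qquad x_{i+1} \le x_i \cdot 4^{x_i^2} \le 2^{2^{x_i}}.$$
The potential can grow by at most $3\ln(1/\delta)$ in total.
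So the hypothesis fails after some number $i = O(\log(1/\delta))$ of rounds, which means that $k^2 < x_i$.
It follows that
$$\log^* k \le \log^* x_0 + 2i = O(\log(1/\delta)).$$
Hence $\delta \le 2^{-\Omega(\log^* k)}$, proving Theorem \ref{thm:muupper}.

\section{Extremal Reductions}

We prove Theorem \ref{thm:main} through the cycle of inequalities
$$\rpm(k) \le O(\bt(k,\infty)) \le O(\bt(k,4)) \le O(\mu(k)) \le O(\rpm(k)).$$
The second is immediate from the definitions.
The other three are proved in the next three subsections.

\subsection{From Minors to Path Systems}

\begin{theorem} \label{thm:upperred}
Every directed graph with $k$ terminals has a reachability-preserving minor with $O(\bt(k,\infty))$ nodes and edges, which can be computed in polynomial time.
\end{theorem}

A \emph{demand pair} is an ordered pair $d=(s,t)$ of distinct terminals such that $s$ reaches $t$.
A \emph{$d$-path} is any $s \leadsto t$ path, and $d$ \emph{requires} an edge if every $d$-path uses it.

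\begin{lemma}[Independence Lemma with Terminals] \label{lem:indep}
Let $H$ be a DAG with $\le k$ terminals, in which every edge is required by some demand pair.
Let $V^*$ be the set of nodes that are terminals or have in-degree $\ge 2$.
Then there is a bridge-free $k$-terminal path system $S$ with
$$\sum_{v \in V^*} \operatorname{indeg}(v) \le \|S\| + 3k^2.$$
\end{lemma}
\begin{proof}
Number the nodes of $H$ as $1,\dots,n$ in topological order.
Give each edge an \emph{owner}, which is a demand pair that requires it.
Let $\last(d)$ be the largest head of an edge owned by $d$, or $0$ if $d$ owns no edges.
Among all possible assignments of owners, we take one that minimizes $\sum_d \last(d)$.

Create a new source $s^-$ and a new sink $s^+$ for each terminal $s$.
Suppose that $d=(s,t)$ owns $m \ge 1$ edges.
These lie on a common path, so they have distinct heads $h_1 < \dots < h_m$.
We add the path
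$$q_d := (s^-, h_1, \dots, h_{m-1}, t^+)$$
to our system.
Note that $h_m$ is left out.
The system is acyclic.
When we discuss paths in $H$, we identify $s^-$ with $s$ and $t^+$ with $t$.
Then every $d$-path visits the nodes of $q_d$ in order, and every node of $q_d$ except its sink is smaller than $\last(d)$.

Suppose for contradiction that there is a bridge with nodes $v_1,\dots,v_b$, arcs $q_{d_1},\dots,q_{d_{b-1}}$, and river $q_d$, where $d=(s,t)$.
Choose any $d_i$-path for each $i$.
We may follow a $d$-path from $s$ to $v_1$, then the $v_i \leadsto v_{i+1}$ segment of the chosen $d_i$-path for each $i$ in turn, and then a $d$-path from $v_b$ to $t$.
Since $H$ is a DAG, the result is a $d$-path, which we call a \emph{detour}.
There are two cases.

\begin{itemize}
\item Suppose that $v_b$ is not a sink.
Then $d$ and $d_{b-1}$ own two different edges entering $v_b$.
A detour enters $v_b$ on the edge owned by $d_{b-1}$.
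So it avoids the edge owned by $d$, although $d$ requires that edge.

\item Suppose that $v_b = t^+$, and write $d' := d_{b-1}$.
Let $e$ be any edge owned by $d$ whose head is larger than $v_1$.
Every detour uses $e$, and does so after $v_1$.
Hence there is an $i$ such that \emph{every} $d_i$-path uses $e$ between $v_i$ and $v_{i+1}$; otherwise we could choose all of the segments to avoid $e$.
In particular $d_i$ requires $e$, so we may make it the new owner of $e$.
We do this for all such edges $e$.

For $i<b-1$, the edges received by $d_i$ have heads $\le v_{i+1} < \last(d_i)$, so $\last(d_i)$ does not change.
In terms of the old values, the new value of $\last(d')$ is at most $\max\{\last(d),\last(d')\}$.
The new value of $\last(d)$ is at most $v_1$.
We have $v_1 < \last(d)$ and $v_1 \le v_{b-1} < \last(d')$, and so $v_1 < \min\{\last(d),\last(d')\}$.
Thus the sum has decreased, contradicting our choice of owners.
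\end{itemize}

So the system is bridge-free.
Let $S$ be the result of deleting its internal nodes of degree $\le 1$, which creates no bridges.

For a node $v$ of $H$, let $\deg(v)$ be its degree before these deletions, and let $z(v)$ count the pairs $d$ with $\last(d)=v$.
Then $\operatorname{indeg}(v) = \deg(v)+z(v)$, and $\sum_v z(v) \le k^2$.
The degrees that are at least $2$ sum to at most $\|S\|$.
A node $v \in V^*$ with $\deg(v)=1$ is a terminal or has $z(v) \ge 1$, so there are at most $k+k^2$ such nodes.
Adding these bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upperred}]
First let $G$ be a DAG.
Delete edges for as long as this preserves reachability among the terminals, and then delete isolated nonterminals.
The resulting graph $H$ satisfies the hypothesis of Lemma \ref{lem:indep}, and each of its nonterminals has an incoming edge.
Next, contract each nonterminal of in-degree $1$ into its in-neighbor.
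Such a contraction changes neither the in-degrees of the other nodes nor the reachability among them.
We are left with a reachability-preserving minor on $V^*$.
It has at most $\bt(k,\infty)+3k^2$ edges, and at most $k$ more nodes than edges.
This suffices, since the system of all $k^2$ two-node paths from sources to sinks shows that $\bt(k,\infty) \ge 2k^2$.

General graphs reduce to DAGs as in \cite{GHP20}.
Repeatedly contract an edge that lies inside a strongly connected component and has a nonterminal endpoint, discarding loops and duplicate edges.
This preserves reachability.
In the end, each component is a single nonterminal or consists only of terminals.
Form the DAG of components, treat those of the second kind as terminals, and keep just one edge of the graph for each edge of this DAG.
The deletions and contractions above can then be performed on these edges.
We also keep the $\le k^2$ edges inside the terminal components.
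\end{proof}

\subsection{From Path Systems to Matchings}

\begin{theorem} \label{thm:pathtomatch}
$\bt(k,4) \le 3\mu(k) + 2k^2 = O(\mu(k))$.
\end{theorem}

Let $S=(V,\Pi)$ be a $k$-terminal path system of bridge girth $>4$.
No two paths have the same source and the same sink.
So we may identify $\Pi$ with the edge set of a bipartite graph $D$ between the sources and the sinks.

At each internal node $v$, form $\lfloor \deg(v)/2 \rfloor \ge \deg(v)/3$ disjoint pairs among the paths through $v$.
These pairs are the edges of a graph $\Gamma$ on the node set $\Pi$, which we call the \emph{crossing graph}.
Two paths share at most one node, so $\Gamma$ is simple, and
\begin{equation} \label{eq:gamma}
\|S\| \le 3|E(\Gamma)| + 2k^2.
\end{equation}
The neighbors of a path $\pi$ in $\Gamma$ meet $\pi$ at distinct nodes, and we order them accordingly.

\begin{lemma} \label{lem:nbrs}
The neighbors of any path $\pi$ in $\Gamma$ form a triangular matching in $D$.
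\end{lemma}
\begin{proof}
Let $q,q'$ be neighbors that meet $\pi$ at $x,y$ respectively, with $x$ before $y$.
Let $u$ be the source of $q$, and let $v$ be the sink of $q'$.
It suffices to show that $(u,v) \notin D$, since this also prevents $q,q'$ from sharing a source or a sink.
Suppose that some path $\rho$ runs from $u$ to $v$.
\begin{itemize}
\item If $\rho=\pi$, then $\pi,q$ form a $2$-bridge on $u,x$.
\item If $\rho=q'$, then there is a $3$-bridge on $u,x,y$, with arcs $q,\pi$ and river $q'$.
\item If $\rho=q$, then there is a $3$-bridge on $x,y,v$, with arcs $\pi,q'$ and river $q$.
\item Otherwise, there is a $4$-bridge on $u,x,y,v$, with arcs $q,\pi,q'$ and river $\rho$. \qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pathtomatch}]
Initially all paths are unmarked.
In step $j$, choose a path (marked or not) with the most unmarked neighbors in $\Gamma$, let $M_j$ be the set of these neighbors, and mark them.
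Stop when no path has an unmarked neighbor.
The sets $M_j$ are disjoint triangular matchings, so $\sum_j |M_j|^2 \le \mu(k)$.

Both endpoints of each edge of $\Gamma$ are eventually marked.
Charge the edge to the endpoint that is marked first, breaking ties arbitrarily.
An edge charged to $\pi \in M_j$ leads to a neighbor that was unmarked just before step $j$.
By the greedy choice, $\pi$ had at most $|M_j|$ such neighbors.
Hence $|E(\Gamma)| \le \sum_j |M_j|^2$, and the theorem follows from \eqref{eq:gamma}.
\end{proof}

\subsection{From Matchings to Minors} \label{sec:lower}

\begin{theorem} \label{thm:lowerred}
$\rpm(k) = \Omega(\mu(k))$.
\end{theorem}

We will build an instance with $8k$ terminals, and remove the factor of $8$ at the end.
Let $D \subseteq X \times Y$ and $\{M_j\}$ realize $\mu(k)$.
Apply the Cleaning Lemma (Lemma \ref{lem:cleaning}) to obtain $\{M'_j\}$ and $D'$, and let $r_j := |M'_j|$.

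\subsubsection{Construction of $G$}

\paragraph{The terminals.}
Each $x \in X \cup Y$ has two \emph{row terminals} $x^1,x^2$ and two \emph{column terminals} $\bar x^1, \bar x^2$.

\paragraph{The grids.}
Write $M'_j$ as $(u_1,v_1),\dots,(u_{r_j},v_{r_j})$.
Take a $2r_j \times 2r_j$ grid of new nonterminal nodes, with all edges directed rightwards or downwards.
Rows are numbered from the top, and columns from the left.
For each $i \in [r_j]$ and $c \in \{1,2\}$:
\begin{itemize}
\item add an edge from $u_i^c$ to the first node of row $2i-2+c$, and an edge from its last node to $v_i^c$;
\item add an edge from $\bar u_i^c$ to the first node of column $2i-2+c$, and an edge from its last node to $\bar v_i^c$.
\end{itemize}
The \emph{piece} $G_j$ is this grid together with these edges and terminals.
Since $M'_j$ is a matching, each terminal has at most one edge in $G_j$.
So $G_j$ can be drawn in a disk without crossings, with its terminals on the boundary in the natural order.
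The graph $G$ is the union of the pieces, which share only terminals.
It is a DAG.

\begin{observation} \label{obs:reach}
Let $(u,v) \in D$.
\begin{enumerate}
\item If $(u,v) \in D'$, then in $G$, $u^1$ reaches $v^1$ and $u^2$ reaches $v^2$, but $u^2$ does not reach $v^1$.
\item If $(u,v) \notin D'$, then in $G$, neither of $u^1,u^2$ reaches either of $v^1,v^2$.
\end{enumerate}
\end{observation}
\begin{proof}
No terminal has both incoming and outgoing edges, so a path from $u^c$ to $v^{c'}$ lies in a single piece $G_j$.
Write $u=u_i$ and $v=v_\ell$ in that piece.
The path never moves up, so $i \le \ell$.
Triangularity in $D$ rules out $i<\ell$.
Thus $(u,v) \in M'_j$ and $c \le c'$.
Conversely, if $(u,v) \in M'_j$, then its two rows provide the claimed paths.
\end{proof}

\subsubsection{The Structure of a Minor}

Fix any reachability-preserving minor $H$ of $G$.
Let $H_j$ be the subgraph of $H$ formed by the edges whose representatives lie in $G_j$.

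\begin{lemma} \label{lem:pieces} ~
\begin{enumerate}
\item Each nonterminal of $H$ lies in at most one $H_j$, and each terminal of $H_j$ is a terminal of $G_j$.
\item A path in $H$ between two distinct terminals contains no other terminal, and it lies in a single $H_j$.
\item If two paths in $H_j$ join four distinct terminals that alternate around the boundary of $G_j$, then the paths share a node.
\end{enumerate}
\end{lemma}
\begin{proof}
The branch set of a nonterminal is connected and avoids all terminals, so it lies inside one grid.
Now let $x$ be a terminal of $H_j$, so that $B(x)$ meets $G_j$.
Any node of $B(x) \cap V(G_j)$ has an undirected path to $x$ inside $B(x)$.
This path meets no other terminal, so it cannot leave $G_j$.
Hence $x$ lies in $G_j$, and $B(x) \cap V(G_j)$ is connected in $G_j$.
This proves the first point.

In $G$, no terminal is both reached by another terminal and able to reach another terminal.
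The same is then true in $H$, so a path between terminals has only nonterminals in its interior.
By the first point, all of its edges lie in the same $H_j$.

Finally, a path between terminals in $H_j$ expands to an undirected path in $G_j$ with the same endpoints, contained in the branch sets of its nodes.
Disjoint paths expand to disjoint paths.
Disjoint paths in a disk cannot have alternating endpoints on its boundary.
\end{proof}

Let $R_j$ be the set of pairs $(a,b) \in [2r_j]^2$ such that the left terminal of row $a$ reaches the right terminal of row $b$ within $H_j$.
Let
$$Z_j := \left\{ \left(\lceil a/2 \rceil, \lceil b/2 \rceil\right) \mid (a,b) \in R_j \right\} \subseteq [r_j]^2.$$

\begin{lemma} \label{lem:closed}
The sets $R_j$ and $Z_j$ are closed.
Moreover, $(2h,2h-1) \notin R_j$ for all $h$, and $F(Z_j) \subseteq D'$.
\end{lemma}
\begin{proof}
Let $(a,b),(a',b') \in R_j$ with $a<a'$ and $b>b'$.
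The two corresponding paths have alternating endpoints, so they share a node.
Switching paths at this node gives $(a,b'),(a',b) \in R_j$.
So $R_j$ is closed.
Strict inequalities between indices in $Z_j$ imply strict inequalities between the underlying rows, so $Z_j$ is closed as well.
The last two claims follow from the two parts of Observation \ref{obs:reach}, since $H$ preserves reachability.
\end{proof}

\subsubsection{Every Pair Uses Its Own Grid}

The \emph{row pairs} are the pairs $(u^c,v^c)$ with $(u,v) \in D'$ and $c \in \{1,2\}$.
A row pair is \emph{native} to $j$ if $(u,v) \in M'_j$, and \emph{foreign} to $j$ otherwise.
We say that $H_j$ \emph{serves} the pair if it contains a $u^c \leadsto v^c$ path.

\begin{lemma} \label{lem:capacity}
If $H_j$ serves a foreign row pair, then it serves fewer than $2r_j$ row pairs in total.
\end{lemma}
\begin{proof}
A foreign pair served by $H_j$ has the form $(u_i^c,v_\ell^c)$, where $(u_i,v_\ell) \in D$ and $i \ne \ell$.
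By triangularity, $\ell<i$.
Call the integer interval $[\ell,i]$ the \emph{span} of this pair.
Each span belongs to at most two pairs.

We first claim that if $\ell<h<i$ for some span $[\ell,i]$, then $H_j$ fails to serve at least one of the native pairs $(u_h^1,v_h^1)$, $(u_h^2,v_h^2)$.
The foreign pair gives some $(a,b) \in R_j$ with $a>2h$ and $b<2h-1$.
Suppose that $R_j$ also contains both $(2h-1,2h-1)$ and $(2h,2h)$.
Applying closure to $(2h,2h)$ and $(a,b)$ gives $(2h,b) \in R_j$.
Applying it to $(2h-1,2h-1)$ and $(2h,b)$ gives $(2h,2h-1) \in R_j$.
This contradicts Lemma \ref{lem:closed}, proving the claim.

Now group the distinct spans into the connected components of their intersection graph.
The union of each group is an interval, and these intervals are pairwise disjoint.
Consider a group of $m \ge 1$ spans, with union $W$.
The set $Z := Z_j \cap (W \times W)$ is closed and has $F(Z) \subseteq D'$.
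Each span in the group gives a different edge of $F(Z)$.
So by the Cleaning Lemma, $m<|W|/4$.

This group accounts for at most $2m$ foreign pairs.
On the other hand, at least $|W|-2m > 2m$ indices of $W$ are not endpoints of any span, and so they lie strictly inside a span.
By the claim, each of these indices has an unserved native pair.
Summing over the groups, the unserved native pairs outnumber the served foreign pairs.
There are $2r_j$ native pairs, so the lemma follows.
\end{proof}

\begin{lemma} \label{lem:native}
Every $H_j$ serves all of its native row pairs.
\end{lemma}
\begin{proof}
There are $\sum_j 2r_j$ row pairs.
Each has a path in $G$, hence in $H$, and hence in some $H_j$ by Lemma \ref{lem:pieces}.
By Lemma \ref{lem:capacity}, each $H_j$ serves at most $2r_j$ of them, and strictly fewer if it serves a foreign pair.
So no $H_j$ serves a foreign pair, and every pair is served where it is native.
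\end{proof}

\subsubsection{Proof Wrapup}

\begin{lemma} \label{lem:count}
Each $H_j$ contains at least $r_j^2$ nonterminals.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:native}, there is a path $P_i$ from $u_i^1$ to $v_i^1$ in $H_j$ for each $i \in [r_j]$.
Suppose that $P_\ell$ and $P_i$ share a node, where $\ell<i$.
Then $(2i-1,2\ell-1) \in R_j$.
Lemma \ref{lem:native} also gives $(2\ell,2\ell) \in R_j$.
By closure, $(2\ell,2\ell-1) \in R_j$, contradicting Lemma \ref{lem:closed}.
So the paths $P_i$ are pairwise disjoint.

The construction is symmetric in rows and columns.
Thus the same argument gives pairwise disjoint paths $Q_i$ from $\bar u_i^1$ to $\bar v_i^1$ in $H_j$.
By Lemma \ref{lem:pieces}, each $P_i$ meets each $Q_\ell$ at a nonterminal.
By disjointness, these $r_j^2$ nodes are distinct.
\end{proof}

The subgraphs $H_j$ share no nonterminals, and so
$$\rpm(8k) \ge \sum_j r_j^2 = \Omega(\mu(k)).$$
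It remains to rescale.
Let $k \ge 8$ and $k' := \lfloor k/8 \rfloor$.
In a partition realizing $\mu(k)$, keep $k'$ uniformly random nodes on each side.
Each edge survives with probability $(k'/k)^2$, so Jensen's inequality gives $\mu(k') \ge (k'/k)^4 \mu(k)$.
Adding isolated terminals shows that $\rpm$ is monotone.
Hence
$$\rpm(k) \ge \rpm(8k') = \Omega(\mu(k')) = \Omega(\mu(k)).$$
This proves Theorem \ref{thm:lowerred}, and completes the proof of Theorem \ref{thm:main}.

\appendix

\section{Proof of the Cleaning Lemma} \label{app:cleaning}

The Sparse Windows property resembles the self-matching property of synchronization strings \cite{HS17}.
We enforce it by erasing bad suffixes, as Grytczuk, Kozik, and Micek \cite{GKM13} do for nonrepetitive sequences.
First we count the closed sets.

\begin{lemma} \label{lem:countclosed}
If $|W|=m$, then $W \times W$ has at most $2^{6m}$ closed subsets.
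\end{lemma}
\begin{proof}
Let $Z$ be closed, and let $A,B$ be its projections to the first and second coordinates.
For $i \in A$, let $\lo(i)$ and $\hi(i)$ be the least and greatest $\ell$ with $(i,\ell) \in Z$.
Both functions are nondecreasing.
Indeed, let $i<i'$.
If $\lo(i)>\lo(i')$, then closure gives $(i,\lo(i')) \in Z$, and if $\hi(i)>\hi(i')$, then it gives $(i',\hi(i)) \in Z$.
Both are impossible.

Next, let $i \in A$ and $\ell \in B$ satisfy $\lo(i)<\ell<\hi(i)$, and choose $i'$ with $(i',\ell) \in Z$.
If $i'<i$, apply closure to $(i',\ell)$ and $(i,\lo(i))$.
If $i'>i$, apply it to $(i,\hi(i))$ and $(i',\ell)$.
In all cases $(i,\ell) \in Z$.
Hence
$$Z = \{(i,\ell) \in A \times B \mid \lo(i) \le \ell \le \hi(i)\}.$$
There are $2^m$ choices for each of $A,B$, and then at most $4^m$ choices for each of the two nondecreasing functions.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cleaning}]
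Sample each edge of $D$ independently with probability $p := 2^{-48}$.

Fix $j$, and index the edges of $M_j$ in order.
For a set $Z$ of index pairs, define $F(Z)$ as in the statement of the lemma.
Call a nonempty set $W$ of indices \emph{bad} if there is a closed $Z \subseteq W \times W$ such that $|F(Z)| \ge |W|/4$ and every edge of $F(Z)$ is sampled.
Here $W$ need not be an interval.
By Lemma \ref{lem:countclosed},
$$\Pr[W \text{ is bad}] \le 2^{6|W|} p^{|W|/4} = 2^{-6|W|}.$$
This event depends only on the edges $(u_i,v_\ell)$ with distinct $i,\ell \in W$, and none of these lie in $M_j$.
So the events for pairwise disjoint sets $W$ are mutually independent, and they are independent of the sampling of $M_j$ itself.

Condition on the sampled edges of $M_j$, and suppose that there are $n \ge 1$ of them.
Push their indices onto a stack in increasing order.
After each push, check whether some top segment of the stack is bad, and if so, pop the shortest such segment.
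Let $M'_j$ consist of the edges whose indices remain at the end.

\paragraph{Sparse Windows.}
Let $W$ be a nonempty set of consecutive entries of the final stack.
Just after its last entry was pushed, $W$ was a top segment.
That entry was not popped, so $W$ is not bad.
All edges of $D'$ are sampled, so every closed $Z \subseteq W \times W$ with $F(Z) \subseteq D'$ has $|F(Z)|<|W|/4$.

\paragraph{Size.}
Record the number of entries popped after each of the $n$ pushes.
These are nonnegative integers with sum at most $n$, so there are at most $\binom{2n}{n} \le 4^n$ possible records.
A record determines the popped sets.
They are pairwise disjoint, and the record can occur only if all of them are bad.
So any fixed record that pops at least $n/2$ entries occurs with probability at most $2^{-3n}$.
By a union bound,
$$\Pr\left[|M'_j| \le n/2\right] \le 4^n \cdot 2^{-3n} \le 1/2.$$
Removing the conditioning, we get
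$$\E\left[|M'_j|^2\right] \ge \E[n^2]/8 \ge p^2|M_j|^2/8.$$
Summing over $j$, some outcome of the sampling has $\sum_j |M'_j|^2 \ge (p^2/8) \sum_j |M_j|^2$.
\end{proof}

\section{Bounds for $g=3$} \label{app:three}

The upper bound below is the branching argument of \cite{AB24, GHP20}, in the language of path systems.
The lower bound shows that $4$ cannot be replaced by $3$ in Theorem \ref{thm:main}.

\begin{theorem}
$\bt(k,3) = \Theta(k^3)$.
\end{theorem}
\begin{proof}
The crossing graph $\Gamma$ and inequality \eqref{eq:gamma} require only bridge girth $>2$.
If two neighbors of a path $\pi$ had the same source, then they would form a $3$-bridge with $\pi$, as in Lemma \ref{lem:nbrs}.
So $\Gamma$ has at most $k^2$ nodes and maximum degree at most $k$, and $\|S\| = O(k^3)$.

For the lower bound, let $r := \lfloor k/2 \rfloor$.
Take $r$ sources and $r$ sinks for rows, and separately $r$ sources and $r$ sinks for columns, each indexed by $\mathbb{Z}_r$.
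Take $r$ disjoint $r \times r$ grids of internal nodes.
In grid $j$, extend row $i$ to a path from row source $i$ to row sink $i+j$, and extend the columns in the same way.
This is a $k$-terminal path system of size $\Theta(k^3)$.
Any two of its paths share at most one node, so it has no $2$-bridges.

The middle node of a $3$-bridge is internal, so its arcs would be a row and a column of the same grid.
By symmetry, suppose that the river is a row.
It meets the column arc, so it belongs to that same grid.
But then it is disjoint from the row arc, a contradiction.
\end{proof}

\end{document}
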